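# Straight skeletons and motorcycle graphs in near-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the straight skeleton of any polygon or planar straight-line graph with $n$ vertices, and the motorcycle graph of $n$ motorcycles, can be computed in $n\log^{O(1)}n$ expected time on the real RAM. The previous bounds were $O(n^{4/3+\varepsilon})$ for motorcycle graphs and non-degenerate skeletons, and $O(n^{17/11+\varepsilon})$ for arbitrary skeletons. We assume neither general position nor bounded precision, and the method also covers positively weighted skeletons. These results follow from one theorem: collisions among growing convex polygons can be detected online in polylogarithmic amortized expected time.

## 1. Introduction

Move the edges of a polygon inwards at unit speed. The traces of the vertices form its *straight skeleton* [1]. The definition extends to planar straight-line graphs [2], and to *weighted* edges that move at different speeds [5, 9]. Eppstein and Erickson [9] isolated the main difficulty in the *motorcycle graph* problem: $n$ points move with constant nonzero velocities, and each crashes when it reaches the track of another.

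**Previous results.** Eppstein and Erickson solved both problems in $O(n^{17/11+\varepsilon})$ time. For motorcycle graphs, Cheng and Vigneron [8] obtained $O(n^{3/2}\log n)$, and Vigneron and Yan [16] obtained $O(n^{4/3+\varepsilon})$. Mamano et al. [11] later saved a logarithmic factor. Cheng, Mencel and Vigneron [7] and Bowers [6] reduced unweighted skeletons to motorcycle graphs in near-linear time. To our knowledge, the best general bounds were the following.

| Problem | Previous bound |
|---|---|
| Motorcycle graph | $O(n^{4/3+\varepsilon})$ [11, 16] |
| Straight skeleton, non-degenerate input | $O(n^{4/3+\varepsilon})$ [6, 7, 16] |
| Straight skeleton, arbitrary input | $O(n^{17/11+\varepsilon})$ [9] |
| Positively weighted skeleton | none better than the preceding row |

Near-linear algorithms were known in special cases, such as simple polygons with $O(\log n)$-bit coordinates [16]. The best known lower bound is $\Omega(n\log n)$ (see [6, 16]). We close the gap up to a polylogarithmic factor.

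**Theorem 1.** *Each of the following can be computed by a Las Vegas real-RAM algorithm in $n\log^{O(1)}n$ expected time:*

1. *the motorcycle graph of $n$ motorcycles with distinct starting points;*
2. *the straight skeleton of any polygon with holes, or any planar straight-line graph, with $n$ vertices;*
3. *the positively weighted straight skeleton of such an input, provided that collinear wavefront edges of different weights never become neighbours.*

The proviso in part 3 excludes a case in which the definition itself is ambiguous [5]. The exponent of the logarithm is large, and we do not optimize it.

**Method.** Earlier general algorithms rely on ray shooting or range searching, which cost a polynomial amount per query. We use instead the fact that the regions eventually swept out do not overlap. The proof has three steps.

- Section 3 reduces the problem to collisions between arbitrary *red* objects and *blue* objects whose extrapolated shapes do not overlap. Section 4 builds a static partition tree on the blue shapes.
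- Red objects descend this tree. A *filter* at each node retains most of them (Section 6). A red object crossing a cell separates the blue material in it for good. It receives a random budget with which to carry out this separation.
- A filter must detect when moving blue material reaches a line. A *watcher* does this by parametric search without a decision procedure (Section 5). It freezes the blue material at a trial time and waits to see whether the clock or a red object arrives first.

The observation that crossing tentative tracks force a crash is due to Vigneron and Yan [16]. Paying for ray shooting by permanent splits of point sets is an idea of Ishaque, Speckmann and Tóth [10]. We also use hull trees [13], parametric search [12], kinetic certificates [3] and the logarithmic method [4].

## 2. Growing polygons

Two sets *meet* if they share a point, and *overlap* if their interiors do. An *object* is a bounded convex polygon
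$$O(t)=\{x\in\mathbb R^2:\langle u_j,x\rangle\le c_j+s_jt\ \text{ for all }j\},$$
with $O(1)$ constraints and all $s_j\ge0$. A clock, with current value $\mathit{now}$, runs in $[0,t_{\max}]$. For a future time $t$, the notation $O(t)$ means the shape that $O$ will have if it is not stopped in the meantime.

The *contact time* of two objects is the last time $t\le t_{\max}$ at which they do not overlap. They are *in contact* if this time equals $\mathit{now}<t_{\max}$. There are three operations.

- **Insert$(O)$** adds an object that currently has nonempty interior and overlaps no other object.
- **Stop$(O)$** fixes the shape of $O$ for good. The object remains as an obstacle.
- **Advance$(t)$** moves the clock to $t$ or to the earliest contact time, whichever is smaller. It reports a pair in contact, if there is one.

Insertions and stops are called *updates*.

**Theorem 2.** *A sequence of at most $N$ operations can be processed online in $N\log^{O(1)}N$ expected time. Here the objects, their insertion and stop times, and the final clock value must be independent of the algorithm's random choices. The order of simultaneous operations may depend on them.*

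Write $O^*$ for the *final shape* of $O$ at the end of the sequence. Final shapes are fixed and pairwise non-overlapping. They are used only in the analysis.

**Conventions.** The notation $\tilde O$ hides factors $\log^{O(1)}N$. A *test* is a geometric predicate of constant description complexity. As a function of time, its outcome has $O(1)$ *breakpoints*. Every geometric quantity we handle is an algebraic function of bounded complexity of $O(1)$ input numbers, so comparisons take constant time.

We use a constant number of sufficiently small or large parameters and handle them symbolically. Only finitely many comparisons can arise, so the run agrees with the run for suitable real values. We write $t^+$ and $t^-$ for times immediately after and before $t$.

All structures put their timers in a common priority queue. Advance executes them chronologically, and finishes all work at an instant before it reports a contact.

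## 3. Reduction to two colours

Sections 4–6 prove the following statement.

**Proposition 3.** *Suppose that at some moment at most $m$ objects are declared blue, and that their shapes at a time $T\ge\mathit{now}$ do not overlap. At most $m$ other objects, present or inserted later, are red. As long as $\mathit{now}\le T$, red–blue contacts can be detected in $\tilde O(m)$ expected total time.*

To apply it, we need to choose $T$.

**Lemma 4.** *Given a set $S$ of $O(q)$ present objects, we can find in $\tilde O(q)$ expected time a time $T\ge\mathit{now}$ and a set $C\subseteq S$ with $|C|\le8q$ such that:*

1. *the objects of $S\setminus C$ do not overlap at time $T$;*
2. *either $T=t_{\max}$, or $C$ contains $q$ disjoint pairs with contact times at most $T$.*

*Proof.* A maximal matching $M(S,t)$ in the overlap graph at time $t$ can be found in $\tilde O(q)$ time. Run the Shamos–Hoey sweep [15], and remove both objects whenever an overlap is found. If $|M(S,t_{\max})|<q$, take its vertices as $C$ and put $T=t_{\max}$.

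Otherwise, sample $|S|$ random pairs. Sort their contact times together with $\mathit{now}$ and $t_{\max}$. Binary search finds consecutive values $t_0<t_1$ with $|M(S,t_0)|<q\le|M(S,t_1)|$; this needs no monotonicity. In the sorted list of all pairs, the longest unsampled run has expected length $\tilde O(q)$. So an expected $\tilde O(q)$ pairs have contact time in $(t_0,t_1)$.

Let $S'$ be $S$ without the vertices of $M(S,t_0)$, and put $M'=M(S,t_1)$. Repeat the following round until $|M'|<2q$ at the end of a round:

> Let $M$ consist of the $q$ pairs of $M'$ with the earliest contact times. Let $T$ be the largest of these times. Replace $M'$ by $M(S',T)$.

Let $C$ consist of the vertices of $M(S,t_0)$, $M$ and $M'$. Then $|C|\le8q$, and both properties hold.

If $T\le t_0$, then $M(S',T)$ is empty and the loop ends. So in every round except the first and last, at least $q$ pairs have contact time in $[T_{\rm new},T_{\rm old})\subset(t_0,t_1)$. These intervals are disjoint, so the expected number of rounds is $\tilde O(1)$. ∎

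*Proof of Theorem 2 from Proposition 3.* For $0\le k\le\lceil\log_2N\rceil$, divide the updates into nested blocks of length $2^k$. A block is *current* from the completion of the preceding block until its own last update.

When a level-$k$ block becomes current, form a set $S$ from the set $C$ of its parent block and the objects inserted since the parent became current. At the top level, $S=\emptyset$. Apply Lemma 4 with $q=2^k$, noting that $|S|\le17q$. Start the structure of Proposition 3 with blue set $A_k=S\setminus C$ and time $T_k=T$. The red objects are those of $C$ and those inserted while the block is current. At level 0, check the pairs within $C$ directly. The total expected cost is $\tilde O(N)$.

At any moment, the sets $A_k$ and the level-0 set $C$ partition the objects. Every pair is monitored unless it lies within a single $A_k$.

Let $t^*$ be the earliest contact time. Fewer than $2^k$ updates have occurred in the current level-$k$ block. So either $T_k=t_{\max}$, or one of its $2^k$ pairs from Lemma 4 has not been updated. In both cases $t^*\le T_k$, so every structure remains valid up to $t^*$.

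Suppose $t^*<t_{\max}$ is attained by a pair within $A_k$. Then $t^*=T_k$, so the pair that has not been updated also attains $t^*$, and that pair lies at lower levels. Repeating this argument, we reach a monitored pair that attains $t^*$. ∎

## 4. Piece trees

A *piece tree* is a binary tree of size $\tilde O(m)$ and height $H=\tilde O(1)$ with the following properties.

- Each node has a *cell*, a closed convex polygon with at most four corners. A line cuts the cell of an internal node into the cells of its children.
- Each point lies in $O(1)$ cells of each depth.
- Each leaf carries at most one *piece* $X(t)$. It is either a fixed point of the leaf cell, or the intersection of the leaf cell with a blue object $O(t)$.

A piece may be empty at first. Once nonempty, it is convex and grows continuously. Its final shape is written $X^*$.

**Proposition 5.** *Given a piece tree, we can produce online, in $\tilde O(m)$ expected time, a list of pairs (red object, piece) that includes each pair by the time its members first meet.*

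*Proof of Proposition 3 from Proposition 5.* We use two piece trees.

*The first tree.* Cut a sufficiently small triangle off each vertex of each blue shape $O(T)$. If a point lies in the trimmed shape, then $O(T)$ contains a half-disk around it. So each point lies in at most two trimmed shapes.

Apply Preparata's trapezoid method [14] to the trimmed shapes, starting from a bounding box. A cell is a leaf if no edge meets its interior. If some edges cross it from its left side to its right side, cut along the median one. Otherwise cut vertically at the median of all vertex abscissae strictly within its $x$-range. The height is $O(\log^2m)$.

Every cell side is vertical, or lies on an edge or on the box. So the sides through a given point have $O(1)$ directions, and the point lies in $O(1)$ cells per depth. As in a segment tree, each edge is used for $O(\log m)$ cuts. Each vertically cut cell contains a vertex. The size and construction time are therefore $\tilde O(m)$. A leaf cell $\Delta$ inside the trimmed shape of $O$ carries the piece $O(t)\cap\Delta$.

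For each listed pair, keep the contact time of the two underlying objects in the priority queue. This detects the contact of a red object with $O$, unless their intersection is a single vertex of $O(T)$.

*The second tree.* Take a balanced tree of axis-parallel rectangles whose pieces are the vertices $z$ of the shapes $O(T)$. For each $z$, consider the blue objects for which $z$ is a vertex of $O(T)$, and the red objects listed with $z$. For each of these that currently contains $z$, maintain its tangent cone at $z$ at time $\mathit{now}^+$. This cone changes $O(1)$ times.

Two objects containing $z$ are in contact exactly when their cones overlap. A standard augmented search tree on the angular intervals finds an overlapping red–blue pair in $\tilde O(1)$ time per change. This detects the remaining contacts. ∎

## 5. Watchers

Fix a piece tree. A *watcher* stores a set of nonempty pieces under insertions, deletions and the passage of time. When a blue object is stopped, its pieces are deleted and reinserted with their new description.

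The watcher assigns each stored piece $X$ a *shadow*. This is either the growing piece itself, or a *frozen* shape $X(\tau)$ with $\tau>\mathit{now}$. In both cases the shadow contains the piece. There are two further operations.

- **Query$(h)$**, for a closed halfplane $h$ that is fixed or grows by uniform translation, returns the first time at which $h$ meets a shadow, together with the piece. It looks ahead only as far as the watcher's next timer.
- **Poke$(X)$** may be called when $X$ has a frozen shadow $X(\tau)$. The poke is *dishonest* if the clock reaches $\tau$ before $X$ is deleted or the watcher is discarded. Otherwise it is *honest*.

Shadows are reassigned only at insertions, deletions, pokes and timer events. The watcher is not told which pokes are honest.

**Lemma 6.** *There is a deterministic watcher with query time $\tilde O(1)$ and the following guarantee, for some $\Lambda=\tilde O(1)$. If there are $I$ insertions and $F$ dishonest pokes, then the number of pokes, the number of timer events, and the time spent outside queries are all at most $\Lambda(I+F)$.*

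The rest of this section proves the lemma.

### 5.1 Bridges

For a set $G$ of pieces, consider the union of their root paths in the piece tree. Fix a time, and take a node with pieces in both subtrees. Choose coordinates in which its cutting line is $x=0$, and put $h_S(s)=\max\{sx+y:(x,y)\in S\}$.

If $S$ lies to the left of the line and $S'$ to the right, then $h_{S'}-h_S$ is nondecreasing. Define
$$\sigma(S,S')=\inf\{s:h_{S'}(s)\ge h_S(s)\}\in[-\infty,\infty].$$
Let $f$ and $\sigma$ be this difference and this threshold for the unions of the pieces in the two subtrees. A piece extreme in direction $(s,1)$ lies in the right subtree if $s\ge\sigma$, and in the left subtree otherwise.

A *bridge* is a pair of pieces $X,X'$, one from each subtree, with $\sigma(X,X')=\sigma$. A second bridge handles the directions $(s,-1)$, and the directions $(\pm1,0)$ need none. Given all bridges in a subtree, we find an extreme piece in any direction with $O(H)$ tests.

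The *bridge procedure* finds a node's bridges from those of its descendants. It maintains an interval $(\alpha,\beta)$, initially $\mathbb R$, with $f(\alpha)<0$ and $f(\beta)\ge0$ at finite endpoints. It descends the left subtree for all $s\in(\alpha,\beta)$ at once. At each node, the branch changes at $O(1)$ values of $s$. For each such value inside the interval, it finds the sign of $f$ by two extreme-piece queries and shrinks the interval. It then descends the right subtree in the same way.

The two leaves reached carry pieces $X,X'$ with $h_{X'}-h_X=f$ on the closure of the final interval. By monotonicity they form a bridge. The procedure makes $O(H^2)$ tests, even if the descendants' bridges are incorrect at the time considered. So the tests of one execution have at most $\nu=O(H^2)$ breakpoints in total.

### 5.2 Groups

The stored pieces are divided into at most $\ell=O(\log N)$ *groups*, of ranks $0,\dots,\ell-1$. Here $2^{\ell-1}$ is at least the number of leaves of the piece tree. A poked piece is removed from its group and inserted again internally.

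At the $j$th insertion, internal or not, let $i\le\ell-1$ be maximal with $2^i\mid j$. Replace all groups of rank at most $i$ by one new group of rank $i$, containing their pieces and the new piece. It has at most $2^i$ pieces.

Let $|G|$ denote the initial size of a group, and $P$ the total number of pokes. Summing over all groups ever formed gives
$$\sum_G|G|\le\ell(I+P).\tag{1}$$
A group undergoes only removals during its life.

### 5.3 Settling nodes

Each node of a group's tree is *settled* or *unsettled*, and has a *deadline*. Leaves are always settled, with infinite deadline. To *reset* a node, make it and all its ancestors unsettled, with infinite deadlines. Initially all internal nodes are reset. Removing a piece resets its ancestors.

An unsettled node is *ready* if its children are settled. A ready node with deadline $d$ runs the bridge procedure for all times in $(\mathit{now},d)$ at once. If no test has a breakpoint in this interval, the node stores the result and becomes settled. A node with one child settles trivially. Otherwise the node halts at the first test that has such a breakpoint, and its *alarm* is the earliest one.

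The alarm of a settled node is its deadline. When the clock reaches an alarm, a settled node is reset, and a ready node reruns the procedure.

By induction from the leaves, the bridges of a settled node are correct from $\mathit{now}^+$ until just before the earliest deadline in its subtree. By continuity, a piece that is extreme at $t^+$ or $t^-$ is also extreme at $t$.

Call it a *step* when a ready node reruns the procedure because its alarm has left the interval $(\mathit{now},d)$. While a node stays ready without being reset, its interval only shrinks and the bridges below it do not change. The sequence of decided tests can therefore only grow. Hence **a node makes at most $\nu$ steps between resets.**

### 5.4 Phases

Let $\kappa=\tilde O(1)$ be a parameter fixed below. Whenever a group is not in a phase and has $w>\kappa$ ready nodes, it starts a *phase of size $w$*. Let $\tau$ be the $\lceil w/2\rceil$th smallest alarm in the group, counting both ready and settled nodes. During the phase all shadows in the group are frozen at $\tau$. Outside phases, the shadows are the pieces themselves.

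The rules of Section 5.3 continue during a phase. The phase ends in one of two ways.

1. The clock reaches $\tau$, and the alarms at $\tau$ have been processed.
2. The group has received $\lceil w/\kappa\rceil$ pokes during the phase. In this case, consider those of the original $w$ ready nodes that had alarm at least $\tau$ and have not been reset since. Each gets deadline $\tau$ and makes a step.

In case 1, each node whose alarm was at most $\tau$ has made a step or been reset. In case 2, the same holds for each ready node whose alarm was at least $\tau$. So **a completed phase of size $w$ contains at least $w/2$ steps or resets.**

*Queries during a phase.* At the start of the phase, mark every node that is ready or has alarm below $\tau$, together with its ancestors. Compute temporary bridges for time $\tau^-$ at these $O(wH)$ nodes, from the bottom up. The other nodes are settled, and their bridges are correct at $\tau^-$. They change before $\tau$ only when a piece is removed, and then we recompute the temporary bridges on its root path. A query needs only one extreme-piece computation at $\tau^-$.

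*Queries outside phases.* Every unsettled node is ready or has a ready descendant. So the group consists of $O(\kappa H)$ settled subtrees, which we query separately. The predicate "$h$ meets a piece of the subtree at time $t$" is monotone in $t$, and one extreme-piece query decides it. Descend the subtree while shrinking a time interval around the first such $t$, as in the bridge procedure. This finds the piece and the time with $O(H^2)$ tests.

### 5.5 Accounting

Call a poke in group $G$ *mature* if $G$ still exists when the clock reaches the frozen time of that poke. Let $M_G$ be the number of mature pokes in $G$.

Every finite deadline is set at the end of a phase, in case 2. That phase sets at most $w$ deadlines and has at least $w/\kappa$ pokes. If one of these deadlines expires, all these pokes are mature. So at most $\kappa M_G$ deadlines expire in $G$.

Counting creation, removals and expiries, there are at most $(H+1)(2|G|+\kappa M_G)$ node resets. An unfinished phase has size at most $|G|$. The two bold statements now show that the phase sizes in $G$ sum to at most
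$$\gamma(|G|+\kappa M_G),\qquad\gamma=O(H^3).\tag{2}$$
A phase of size $w$ has at most $2w/\kappa$ pokes. So $G$ receives at most $2\gamma|G|/\kappa+2\gamma M_G$ pokes.

After an honest mature poke of $X$ in $G$, the piece $X$ is deleted from the watcher while $G$ still exists. Charge the poke to the first such deletion. A piece is poked at most once per group, and at most $\ell$ groups exist at the time of the deletion. There are at most $I$ deletions, so
$$\sum_GM_G\le F+\ell I.\tag{3}$$

Choose $\kappa=4\gamma\ell$. Then (1) and (3) give
$$P\le\tfrac12(I+P)+2\gamma(F+\ell I),$$
so $P=\tilde O(I+F)$. Each reset or step costs $\tilde O(1)$, and starting a phase of size $w$ costs $\tilde O(w)$. By (1)–(3), the time and the number of timer events are also $\tilde O(I+F)$. This proves Lemma 6. ∎

## 6. Filters

Fix an internal node of the piece tree, with cell $\Delta$ and $p$ pieces in its subtree. Red objects are *offered* to its filter over time. The filter may *release* an offered object at any time, and must release it once the object meets one of these pieces.

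**Lemma 7.** *Let $a$ be the number of offered objects, and $v$ the number of vertices of final red shapes in $\Delta$. There is a filter that takes $\tilde O(p+1+\mathbb Ea)$ expected time and releases, in expectation, at most*
$$\tfrac14\,\mathbb Ea+\tilde O(p+1+\mathbb Ev)$$
*objects.*

*Proof of Proposition 5 from Lemma 7.* Offer every red object to the root. When a node releases an object, offer it to both children. At a leaf, list it with the leaf's piece. By the time a red object meets a piece, every ancestor of the piece has released it, so the pair is listed.

Let $a_d$ be the expected number of offers at depth $d$. The values $p+1$ sum to $\tilde O(m)$ at each depth. So do the values $v$, because a point lies in $O(1)$ cells per depth. Hence $a_{d+1}\le a_d/2+\tilde O(m)$. Since $a_0\le m$, every $a_d$ is $\tilde O(m)$, and so is the total expected time. ∎

The rest of this section proves Lemma 7.

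### 6.1 Bands

Call a convex polygon $Q$ with nonempty interior *clean* if it meets $\Delta$ but has no vertex in $\Delta$. Suppose that $Q$ is clean and contains no corner of $\Delta$. Then each edge of $Q$ that meets $\Delta$ passes right through it. It cuts off a *pocket*: a component of $\Delta\setminus Q$, equal to the intersection of $\Delta$ with an open halfplane.

Each pocket contains a corner of $\Delta$. There are at least two pockets, since otherwise $Q$ would contain a corner. Their closures are disjoint, and the rest of $\Delta$ lies in the interior of $Q$.

If there are exactly two pockets, call $Q$ a *band*. Its *type* is the resulting partition of the corners. For each type, name one part lower and the other upper, and write $L(Q)$ and $U(Q)$ for the corresponding pockets. Define a strict partial order on the bands of one type by
$$Q\prec Q'\iff\overline{L(Q)}\subset L(Q')\ \text{ and }\ \overline{U(Q')}\subset U(Q).$$

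**Lemma 8.**

1. *A clean polygon contained in a band is a band of the same type.*
2. *In a family of non-overlapping clean polygons, all but $O(1)$ are bands.*
3. *Two non-overlapping bands of one type can be named $Q,Q'$ so that $K\prec K'$ for all clean $K\subseteq Q$ and $K'\subseteq Q'$.*
4. *If a convex subset of $\Delta$ meets three non-overlapping bands of one type, then it is not a single point, and it meets the interior of one of them.*

*Proof.* (1) The smaller polygon contains no corner. Each of its pockets contains a corner, and hence a whole pocket of the band. It has at least two pockets, so it has exactly two, with the same corners.

(2) A clean polygon containing a corner contains a half-disk around it. So at most two members contain any given corner. Let $Q,Q'$ be members containing no corner. The convex set $Q'\cap\Delta$ avoids the interior of $Q$, so it lies in the closure of one pocket $\Pi$ of $Q$. The convex set $\Delta\setminus\overline\Pi$ then lies in a single pocket of $Q'$. If $Q$ has three or more pockets, it follows that $Q$ and $Q'$ partition the corners differently. There are only $O(1)$ partitions.

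(3) By the same argument, we can name the bands so that
$$\Delta\setminus\overline{U(Q)}\subseteq L(Q')\quad\text{and}\quad\Delta\setminus\overline{L(Q')}\subseteq U(Q).$$
The set $\overline{L(K)}$ is disjoint from $\overline{U(K)}\supseteq\overline{U(Q)}$. So it lies in $L(Q')\subseteq L(K')$. The other inclusion is symmetric.

(4) Order the bands as $Q_1\prec Q_2\prec Q_3$. The set meets both $\overline{L(Q_2)}$ and $\overline{U(Q_2)}$, which are disjoint closed sets. Being connected, it also meets the interior of $Q_2$. ∎

Call a red object $R$ *regular* if $R^*$ misses $\Delta$, or if $R^*$ is a band that meets none of the $p$ final pieces. Regularity does not depend on the filter's random choices.

A final piece is either a point, or part of a blue final shape, in which case it avoids the interiors of the red final shapes. By parts 2 and 4 of Lemma 8, the number $b$ of irregular red objects satisfies
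$$b\le v+O(p+1).\tag{4}$$

### 6.2 Claims

For a growing red object $R$, the times at which it has a vertex in $\Delta$ form $O(1)$ closed intervals $[\alpha,\beta]$. Extend each to $[\alpha,\beta+\eta)$, with $\eta>0$ sufficiently small. The *claim* of $R$ at time $t$ is $R(t')$, where $t'\ge t$ is the first time outside the extended intervals. The claim of a stopped object is its shape.

We release $R$ at once in three cases:

- no such $t'$ exists;
- $R$ is stopped and has a vertex in $\Delta$;
- its claim meets $\Delta$ and is not a band.

Until release, the claim contains $R$ and only grows. Its description changes $O(1)$ times. While the claim misses $\Delta$, we only keep a timer for it. Once it is a band, its type is fixed, by Lemma 8(1).

If $R^*$ has no vertex in $\Delta$, then the time at which $R$ stops, or the sequence ends, lies outside the extended intervals. Hence **every claim of a regular object $R$ lies in $R^*$.** By Lemma 8(1), none of the three cases applies to a regular object.

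### 6.3 The structure for one type

We keep a separate structure for each of the $O(1)$ types. It *holds* a list of claims $K_1\prec\dots\prec K_r$, each with a positive integer *energy*. The list defines gaps $0,\dots,r$, and each gap has a watcher. Every nonempty piece is stored in one gap. The invariant is:

> A piece in gap $i$ lies in $U(K_j)$ for all $j\le i$, and in $L(K_j)$ for all $j>i$.

In particular, no held claim meets a piece, so the filter is correct.

The *fences* of a claim $K$ are the two closed halfplanes whose complements in $\Delta$ are $L(K)$ and $U(K)$. We query each watcher with the fences bounding its gap, and repeat the queries whenever the watcher or a fence changes.

An object is released when its energy reaches zero. When a held object is released, its two gaps merge, and we move the pieces of the smaller into the watcher of the larger.

Let $\rho=\tilde O(1)$ be an integer fixed below. At each instant, after the releases of Section 6.2, repeatedly apply the first applicable rule.

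1. **Duel.** If two consecutive held claims violate $\prec$, subtract the smaller of their energies from both.

2. **Guard.** Suppose a shadow meets a fence bounding its gap, and the fence belongs to $K$. If the piece itself meets the fence, release $K$. Otherwise poke the piece and subtract 1 from the energy of $K$.

3. **New piece.** When a piece becomes nonempty, find its gap by binary search. If the search encounters a claim that the piece meets, release that claim and try again later at the same instant.

4. **New claim.** When a claim $K$ of this type appears, locate it in the list by the point where the edge bounding $L(K)$ meets a fixed side of $\Delta$. If $\prec$ fails with a neighbour, release $K$ and subtract 1 from the energy of that neighbour. Otherwise draw a fresh random *budget* $B\in\{1,\dots,p+1\}$ with
$$\Pr[B\ge j]=1/j,$$
give $K$ energy $\rho B$, and try to split the gap.

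To split the gap, make an attempt with each fence of $K$ in turn. Repeatedly ask for a shadow that currently meets the fence. If the piece itself meets the fence, take it out of the watcher. Otherwise poke it and subtract 1 from the energy of $K$. End the attempt when no such shadow remains, when $B+1$ pieces have been taken out, or when the energy runs out.

The attempt *succeeds* if no such shadow remains, energy is left, at most $B$ pieces were taken out, and none of them meets $K$. These pieces then form a new gap, and $K$ joins the list. After a failed attempt, put the pieces back. Release $K$ if its energy runs out or both attempts fail.

When rules 1 and 2 no longer apply, the list is a chain and each piece avoids the fences bounding its gap. This implies the invariant. Rules 3 and 4 preserve it.

### 6.4 Analysis

We need three observations.

**(A)** *Two regular objects never duel, and one never causes the rejection of the other in rule 4.* This follows from Lemma 8(3).

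**(B)** *A claim released because a piece meets it or its fence belongs to an irregular object.* Suppose a piece that once lay in $L(K)$ now meets the corresponding fence. It is not contained in $L(K)$. It is not contained in $U(K)$ either, since pockets only shrink. Being connected, it meets $K$. The upper case is symmetric. A regular claim lies in $R^*$, which meets no piece.

**(C)** *Every poke paid for by a regular object is honest.* The piece lies in a pocket of $K$, and its convex shadow $X(\tau)$ reaches the fence. So $X(\tau)$ meets $K\subseteq R^*$. But $X^*$ misses $R^*$. Hence the blue object is stopped before $\tau$, or the sequence ends before $\tau$.

We analyse one type; summing over the types changes only constants. Let $W$ be the sum of all budgets, and $W'$ the sum of the budgets of irregular objects. Each budget is independent of the past and has mean $O(\log N)$, so
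$$\mathbb EW=O(\log N)\,\mathbb Ea,\qquad\mathbb EW'=O(\log N)\,\mathbb Eb.\tag{5}$$

*Watcher operations.* New pieces and stops cause at most $2p$ insertions, and splitting attempts cause $O(W)$. For merges, consider $\Phi=\sum s\log_2s$, summed over the gap sizes $s$. A merge that moves $s$ pieces raises $\Phi$ by at least $s$. A split with budget $B$ lowers it by $O(B\log N)$, and nothing else lowers it. Since $0\le\Phi\le p\log_2p$, the total number of insertions is
$$I=O((p+W)\log N).\tag{6}$$
By (C), at most $\rho W'$ pokes are dishonest. By Lemma 6, there are $P\le\Lambda(I+\rho W')$ pokes in all. Lemma 6, (5), (6) and $W'\le W$ also give the claimed running time.

*Exhausted objects.* Let $Y$ be the sum of the budgets of the regular objects whose energy runs out. Regular objects lose at most $P$ energy to pokes. By (A), they lose at most $\rho W'$ in duels and at most $b$ through rejections. Hence
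$$Y\le\frac{P+\rho W'+b}{\rho}\le\frac{\Lambda I}{\rho}+(\Lambda+1)W'+b.\tag{7}$$

*Failed splits.* Consider a regular object that draws a budget. Each piece in its gap lies in one of its two pockets. Let $k$ be the smaller of the two counts. This number is determined before $B$ is drawn.

If $B\ge k$, then the object either runs out of energy at some time, or is held for the rest of the filter's life. Call it *permanent* in the second case.

Take the permanent objects in order of admission, and use their final shapes to refine a partition of the nonempty final pieces. When one is admitted, all earlier ones are still held. So the pieces of its gap belong to a single class, which it splits into two parts of size at least $k$ each. A piece lies in the smaller part at most $\log_2p$ times. So the values $k$ of the permanent objects sum to at most $p\log_2p$.

Summing over all regular objects that draw a budget, we obtain
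$$\sum k\cdot\mathbf 1[B\ge k]\le p\log_2p+Y.\tag{8}$$
Conditioned on the past, each term with $k\ge1$ has expectation exactly 1. So the expected number of regular objects with $k\ge1$ is at most $p\log_2p+\mathbb EY$. These include all regular objects with $B<k$.

*Total releases.* By (A) and (B), a released object falls into one of four classes:

- it is irregular (at most $b$ objects);
- it is regular and is rejected by an irregular neighbour (at most $\rho W'$);
- it is regular and runs out of energy (at most $Y$);
- it is regular and has $B<k$ (at most $p\log_2p+\mathbb EY$ in expectation).

By (5)–(7), the expected number of releases is at most
$$O\!\left(\frac{\Lambda\log^2N}{\rho}\right)\mathbb Ea+\tilde O(p+\mathbb Eb).$$
Take $\rho$ to be a sufficiently large constant multiple of $\Lambda\log^2N$, and apply (4). This proves Lemma 7, and with it Theorem 2. ∎

## 7. Proof of Theorem 1

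In both applications we take $t_{\max}$ sufficiently large.

### 7.1 Straight skeletons

We use the standard wavefront definition [1, 2, 5]. The wavefront bounds the open region not yet swept, and each of its edges translates at its own positive speed. An *event point* at time $t$ is a point where an edge has shrunk to length zero, or through which the wavefront passes more than once.

At an event, zero-length edges vanish. Coinciding portions of opposite edges also vanish, and become skeleton arcs. Each sector of the unswept region at an event point receives a new wavefront vertex.

We use two standard facts, which hold for positive weights (see [2, 5]).

- The wavefront reaches each point at only one time, and the regions swept by different edges do not overlap.
- The skeleton has $O(n)$ arcs. Indeed, it is plane, it has one face per initial wavefront edge, and its interior nodes have degree at least three.

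Call an edge *involved* at time $t$ if it contains an event point. We regard an involved edge as ending at $t$, and its remaining parts as new edges. Each new edge has a new vertex as an endpoint, so there are $O(n)$ edges over the whole process.

During its life an edge sweeps a trapezoid. It is bounded by the initial position of the edge, the tracks of its two endpoints, and its current position. This is an object in the sense of Section 2. We insert it a sufficiently short time after the edge is created, so that it has nonempty interior.

*Algorithm.* Keep the collapse times of the edges in a priority queue, and advance to the next collapse or contact. At that time $t$, do the following.

1. Stop the trapezoids of all zero-length edges.
2. While Advance$(t)$ reports a pair, stop its growing members.
3. Take the edges just stopped, together with their wavefront neighbours. Find the event points among them by a plane sweep. Stop the remaining involved edges, and create the new vertices and edges.

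Correctness rests on two claims.

*Step 2 stops only involved edges.* Suppose the growing trapezoid $Q$ of an uninvolved edge $e$ is in contact with $Q'$. In the true process $Q$ keeps growing, so $Q(t+\delta)$ does not overlap $Q'(t)$ for small $\delta>0$. The overlap therefore lies in the part of $Q'$ added after time $t$.

Letting $\delta\to0$, we find that $Q(t)$ contains a point $y$ of the current edge $e'$ of $Q'$. The wavefront reaches $y$ only at time $t$, so $y\in e$. As $y$ is not an event point, $e$ and $e'$ are neighbours at $y$. But then the line traced by their common vertex separates $Q$ from $Q'$ at all times, a contradiction.

*After step 2, every involved edge is stopped or has a stopped neighbour.* Suppose that $e$ contains an event point $z$, and that neither $e$ nor its neighbours are stopped. These edges then have positive length.

If $z$ is interior to $e$, then immediately after $t$ it is interior to the trapezoid of $e$. If $z$ is an endpoint of $e$, then immediately after $t$ it is interior to the union of the trapezoids of $e$ and its neighbour at $z$. In both cases some further edge contains $z$, because $z$ is an event point. Its trapezoid contains $z$ and has nonempty interior. So a pair is still in contact, a contradiction.

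Thus the algorithm finds every event and stops exactly the involved edges. Step 3 takes $O(\log n)$ time per involved edge. There are $O(n)$ operations, and the objects and their insertion and stop times are determined by the input. Theorem 2 gives parts 2 and 3 of Theorem 1.

### 7.2 Motorcycle graphs

Motorcycle $i$ starts at $p_i$ with velocity $v_i$. It crashes when it is at a point that another motorcycle visits at the same time or has visited earlier.

By sorting, find an acute angle smaller than every angle between two distinct directions of travel. Let $D_i$ be an isosceles triangle with this apex angle, with its apex at the origin and pointing along $v_i$. For sufficiently small $\varepsilon>0$, insert at time 0 the objects
$$O_i(t)=[p_i,\,p_i+tv_i]+\varepsilon D_i.$$
The edge directions do not depend on $\varepsilon$, so all contact and stop times are affine functions of $\varepsilon$.

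Suppose a pair is reported at time $t+O(\varepsilon)$, where $t$ does not depend on $\varepsilon$. Stop each running member whose position at time $t$ lies on the other's track up to time $t$, and record its crash at $t$.

We prove correctness by induction over time. In any contact, the tip of a running object is within $O(\varepsilon)$ of the other object. So every report reveals a true crash and stops at least one object. Conversely, suppose that motorcycle $i$ truly crashes at a point $z$ at time $t$.

- Suppose $z$ is first visited at time $t$. Then several motorcycles arrive together. Their directions are distinct, since otherwise one would already have crashed at another's starting point. Until time $t$, their objects lie near $z$ in cones that meet only at $z$, and no other object is nearby. So all of them reach $z$. Any that continued would overlap the others, so all are stopped exactly at $t$.

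- Suppose $z$ was visited earlier. The object of a first visitor contains $z$, either because it passed through $z$ or by the previous case. Immediately after $t$, the point $z$ would be interior to $O_i$. So $i$ is stopped, at its first contact with the object of an earlier visitor of $z$. This happens within $O(\varepsilon)$ of $t$.

In both cases the stop time is independent of the order of the reports. There are $O(n)$ operations, and Theorem 2 gives part 1. ∎

It remains open whether a deterministic algorithm achieves near-linear time, and whether $O(n\log n)$ is possible.
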